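\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,bbm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\1}{\mathbbm{1}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\hB}{\widehat{B}}
\newcommand{\hT}{\widehat{T}}
\newcommand{\hg}{\hat{\mathfrak g}}
\newcommand{\hb}{\hat{\mathfrak b}}
\newcommand{\hn}{\hat{\mathfrak n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\bsigma}{\boldsymbol{\sigma}}
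\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Sht}{\mathrm{Sht}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\Sat}{\mathrm{Sat}}
\newcommand{\ABV}{\mathrm{ABV}}
\newcommand{\pH}{{}^{p}\!H}
\newcommand{\Ev}{\mathsf{Ev}}
\newcommand{\Sh}{\mathsf{Sh}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\SSu}{SS}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title[Microlocal Arthur packets and cusp forms]
{Microlocal Arthur packets and the local components of cusp forms}
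\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split adjoint simple group over a global function field whose constant field is large in terms of the root system. We show that every Iwahori-spherical local component of a cuspidal automorphic representation of $G$ lies in the ABV-packet of the localisation of its global parameter. The genus, the characteristic and the ramification at other places are arbitrary, and $G$ may be exceptional. The proof attaches to a cusp form a conormal vector, made of a monodromy operator and a Lefschetz operator on the cohomology of shtukas. We show that this vector lies in the characteristic variety of the perverse sheaf of the local component, and that it is generic. Only the last step uses the size of the constant field.
\end{abstract}

\maketitle

\section{Introduction}

Arthur introduced his packets in \cite{Ar} for a global purpose: a discrete automorphic representation with parameter $\psi$ should have its component at each place $v$ in a finite set $\Pi_{\psi_v}$. For classical groups these sets are constructed by twisted endoscopy \cite{ArB}. For an arbitrary non-archimedean group, Vogan \cite{Vo} proposed to define them through the characteristic varieties of perverse sheaves on a space of Langlands parameters. The resulting sets, studied in \cite{CFMMX}, are called ABV-packets. Cunningham, Fiori and Zhang \cite{CFZ} computed them for the subregular infinitesimal parameter of $G_2$, and set out to justify calling them Arthur packets.

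ABV-packets of Arthur type are known to be Arthur's packets for $\GL_n$ \cite{CR}, and there is a conditional comparison for classical groups \cite{CHL}. Their relation to stable distributions is studied in \cite{CO}. For $G_2$ in characteristic zero, packets have also been built from theta correspondences and triality \cite{GGJ,Tak}. These constructions pass through a larger group, and no such group is available for $E_8$. In this paper we go back to Arthur's original requirement and test it directly, in all types at once.
\begin{quotation}\itshape
Does a local component of a cuspidal automorphic representation belong to the ABV-packet predicted by its global parameter?
\end{quotation}

\subsection{Parameters of cusp forms}

The question has a precise meaning over function fields, where global parameters exist. Let $X$ be a smooth projective geometrically connected curve over $\FF_q$, with function field $F$, and let $G$ be a split adjoint simple group. V.~Lafforgue \cite{VL} decomposes the space of cusp forms on $G$ into $G(\mathbb A_F)$-modules $\mathfrak H_\sigma$, indexed by semisimple $\ell$-adic Galois representations $\sigma$ with values in $\hG$. We say that an irreducible $\pi\subset\mathfrak H_\sigma$ has parameter $\sigma$. We write $\sigma_v$ for the Langlands parameter obtained from $\sigma$ by restriction to $v$ and Frobenius-semisimplification; it includes the monodromy operator.

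By Genestier and Lafforgue \cite{GL}, the semisimplification of $\sigma_v$ depends only on $\pi_v$. At unramified places, Arthur's prediction is proved in \cite{GLR2} for everywhere unramified $\pi$, and in the preprints \cite{OA1,OA2} at arbitrary level. At ramified places, temperedness is proved in \cite{OA3} for globally generic $\pi$ on exceptional groups. These results do not say which representations with a given infinitesimal parameter can occur at a ramified place of a non-tempered cusp form.

\subsection{Main results}

\begin{theorem}[See also Theorem~\ref{thm:main}]\label{intro:main}
There is a number $q_0$, depending only on the root system of $G$, with the following property. Suppose $q\ge q_0$. Let $\pi$ be a cuspidal automorphic representation of $G(\mathbb A_F)$ with parameter $\sigma$, and let $v$ be a place at which $\pi_v$ has a nonzero Iwahori-fixed vector. Then
\[
\pi_v\in\Pi^{\ABV}_{\sigma_v}(G(F_v)).
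\]
\end{theorem}

The proof does not use \cite{GLR2,OA1,OA2,OA3}. If we add the main theorem of \cite{OA1}, then $\sigma$ comes from an Arthur parameter $\psi$ and the conclusion reads $\pi_v\in\Pi_{\psi_v}(G(F_v))$; see Corollary~\ref{cor:arthur}. For $G_2$ and the subregular infinitesimal parameter, the outcome is displayed in Table~\ref{table:G2}.

Theorem~\ref{intro:main} is deduced from two results which hold for every $q$. To a cusp form $f$ we attach a set $\Supp(f)$ of pairs $(\sigma',\xi)$. Here $\sigma'$ has semisimplification $\sigma$, and $\xi\in\hg$ is a nilpotent element which records the action of a Lefschetz operator on $f$. Write $\cP(\pi_v)$ for the perverse sheaf attached to $\pi_v$, and $\SSu$ for its characteristic variety.

\begin{theorem}[See also Theorem~\ref{thm:local} and Lemma~\ref{lem:localise}]\label{intro:local}
Let $f\in\pi$ be a pure tensor which is Iwahori-fixed at $v$. Let $(\sigma,\xi)\in\Supp(f)$ be in the normal form of Lemma~\ref{lem:normal}, and let $x$ be the monodromy operator of $\sigma$ at $v$. Then $(x,\xi)\in\SSu\cP(\pi_v)$.
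\end{theorem}

Taking $\xi=0$ shows that $\sigma_v$ lies in the closure of the orbit of the Langlands parameter of $\pi_v$. To reach the packet one needs $\xi$ to be large. Let $\nu\in\hg$ be the real semisimple element which records the weights of $\sigma$, and let $h_\xi$ be a neutral element for $\xi$.

\begin{theorem}[See also Theorem~\ref{thm:lefschetz}]\label{intro:lefschetz}
There is a constant $C$, depending only on the root system, such that $\Supp(f)$ contains a pair $(\sigma',\xi)$ with
$\|h_\xi/2\|\ge\|\nu\|-\log_q C$.
\end{theorem}

\subsection{Strategy of the proof}

For Theorem~\ref{intro:local} we move a leg of the shtukas to $v$. Their cohomology then becomes the value of a functor on the coherent Springer sheaf, and the pair $(x,\xi)$ acts through coherent singular support. A calculation with Hodge modules shows that the part of the coherent Springer sheaf belonging to $\pi_v$ has its singular support in $\SSu\cP(\pi_v)$.

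For Theorem~\ref{intro:lefschetz} we apply a large Hecke functor to a skyscraper sheaf on the stack of $G$-bundles. By the relative hard Lefschetz theorem, the identity map of a constituent of high weight factors through a high power of the Lefschetz operator. If that power kills $f$, the constituent is orthogonal to $f$. The remaining constituents have low weight, and a bound on their Betti numbers gives a bound on the Hecke eigenvalues of $f$.

\subsection{Relation to other work}

That Arthur's $\SL_2$ should be detected by coherent singular support is an idea of Arinkin and Gaitsgory \cite{AG}. It is developed for everywhere unramified automorphic functions in \cite{GLR1,GLR2}, where the counterpart of Theorem~\ref{intro:lefschetz} is obtained from the geometric Langlands correspondence. Dat \cite{Dat} used monodromy and Lefschetz operators together on the Drinfeld tower. Salmon \cite{Sal} used nearby cycles on shtukas to bound monodromy in terms of two-sided cells.

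The link between coherent Springer sheaves and filtered $\mathcal D$-modules on Vogan varieties appears in \cite{BCHN2,BMK}; Proposition~\ref{prop:springer} is a pointwise form of it. See also \cite{Tam}. Our definition of $\Supp(f)$ extends a construction of Drinfeld, Lafforgue and Zhu \cite{LZ}. Bounding Hecke eigenvalues by perverse amplitude and Betti numbers is the method of Sawin and Templier \cite{ST}. The argument of \cite{OA1} also compares weights with cohomological degrees, by means of a trace identity.

\subsection{What is not proved}

We do not remove the hypothesis $q\ge q_0$. It enters only through the exponential bound of Lemma~\ref{lem:betti}; a subexponential bound there would give Theorem~\ref{intro:main} for all $q$. We do not treat components without Iwahori-fixed vectors, and we prove no multiplicity formula.

\subsection{Structure of the paper}

Section~\ref{sec:main} defines $\Supp(f)$ and deduces the main result from Theorems~\ref{thm:local} and~\ref{thm:lefschetz}. These are proved in Sections~\ref{sec:local} and~\ref{sec:lefschetz}, which are independent of each other.

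\section{Main results on cuspidal representations}\label{sec:main}

\subsection{Notation}

Let $E=\overline{\mathbb Q}_\ell$, with $\ell\nmid q$, and fix an isomorphism $E\cong\CC$. The dual group $\hG$ is simple and simply connected. On semisimple elements of $\hg$ with real eigenvalues we use the norm $\|\cdot\|$ given by the Killing form, so the eigenvalues of $\ad\nu$ are at most $\|\nu\|$ in absolute value. Weights carry the dual norm, and $U_\mu$ is the irreducible representation with highest weight $\mu$. A semisimple element of $\hG$ is \emph{compact} if its eigenvalues have absolute value $1$.

We write $\Fr_v$ for an arithmetic Frobenius element at $v$, with $|\Fr_v|=q_v$. The Satake and Kazhdan--Lusztig parametrisations are both normalised to agree with \cite{VL} on unramified representations.

\subsection{ABV-packets}\label{ssec:abv}

For a semisimple $s\in\hG$, let $H_s$ be its centraliser, which is connected, and put
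\begin{gather*}
V_s=\{x\in\hg:\Ad(s)x=q_vx\},\qquad
V_s^*=\{\xi\in\hg:\Ad(s)\xi=q_v^{-1}\xi\},\\
\Lambda_s=\{(x,\xi)\in V_s\times V_s^*:[x,\xi]=0\}.
\end{gather*}
Then $\Lambda_s$ is the union of the conormal bundles to the finitely many $H_s$-orbits in $V_s$. An unramified Langlands parameter $\phi$ is a pair $(s,x)$ with $x\in V_s$, up to conjugacy. Let $C_\phi$ be the $H_s$-orbit of $x$.

Let $\cH$ be the Iwahori--Hecke algebra of $G(F_v)$, and let $E[\hT]\subset\cH$ be its Bernstein subalgebra. For $t\in\hT$ conjugate to $s$, let $\widetilde V_t$ be the smooth variety of pairs $(\hB,x)$, where $\hB$ is a Borel subgroup containing $s$, the image of $s$ in $\hB/[\hB,\hB]=\hT$ is $t$, and $x\in V_s\cap\Lie\hB$. The projection $\rho_t:\widetilde V_t\to V_s$ is projective. We use two facts.
\begin{enumerate}
\item[(L1)] The simple $\cH$-modules $L$ with central character $s$ correspond to the simple perverse sheaves $\cP(L)$ that occur in $\bigoplus_t\rho_{t*}\1$. The generalised $t$-weight space of $L$ has dimension
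\[
\dim L_t=\sum_j\,[\pH^j(\rho_{t*}\1):\cP(L)].
\]
See \cite{KL} and \cite[Section~8.6]{CG}.
\item[(L2)] The functions $t\mapsto\dim L_t$, for simple $L$, are linearly independent. This is \cite[Theorem~5.5]{EM}, combined with the reduction to graded Hecke algebras \cite{Lu}. The reduction involves no disconnected groups, since $\hG$ is simply connected.
\end{enumerate}

For an irreducible Iwahori-spherical $\pi_v$ put $\cP(\pi_v)=\cP(\pi_v^{\Iw})$. Following \cite{Vo}, $\pi_v$ belongs to $\Pi^{\ABV}_\phi(G(F_v))$, for $\phi=(s,x)$, when $\pi_v^{\Iw}$ has central character $s$ and
\[
T^*_{C_\phi}V_s\subset\SSu\cP(\pi_v).
\]
In \cite{CFMMX,CFZ} this condition is expressed by vanishing cycles at a generic conormal vector. When $\phi$ comes from an Arthur parameter $\psi$ we write $\Pi_\psi$ for $\Pi^{\ABV}_\phi$.

\begin{lemma}\label{lem:generic}
Let $(x,h_1,x^-)$ and $(\xi^+,h_2,\xi)$ be commuting $\mathfrak{sl}_2$-triples, possibly zero. Let
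$s=c\,q_v^{(h_1+h_2)/2+\nu'}$,
where $c$ is compact, $\nu'$ is real semisimple, and $c$ and $\nu'$ commute with each other and with both triples. If $\|\nu'\|<1$, then the $H_s$-orbit of $(x,\xi)$ is open in $\Lambda_s$. In that case $(x,\xi)\in\SSu\cP(\pi_v)$ implies $\pi_v\in\Pi^{\ABV}_{(s,x)}$.
\end{lemma}

\begin{proof}
The Zariski tangent space of $\Lambda_s$ at $(x,\xi)$, modulo that of the orbit, is the middle cohomology of
\[
\Lie H_s\longrightarrow V_s\oplus V_s^*\longrightarrow\Lie H_s .
\]
This is a summand of the Koszul complex $\hg\to\hg\oplus\hg\to\hg$ of $\ad x$ and $\ad\xi$. By the K\"unneth formula, the middle cohomology of that complex consists of the vectors in the first copy of $\hg$ which are lowest for both triples, and the vectors in the second copy which are highest for both. On the former, the eigenvalues of $s$ have absolute value at most $q_v^{\|\nu'\|}<q_v$. On the latter they have absolute value greater than $q_v^{-1}$. So neither contributes, and the orbit is open.

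It follows that $(x,\xi)$ lies on only one irreducible component of $\Lambda_s$, namely the closure of the conormal bundle to the orbit of $x$. Since $\SSu\cP(\pi_v)$ is a union of components, the last claim follows.
\end{proof}

\subsection{Cohomology of shtukas}\label{ssec:shtukas}

Fix $\pi\subset\mathfrak H_\sigma$ and $v$ as in Theorem~\ref{intro:main}, and a nonzero pure tensor $f\in\pi$ which is Iwahori-fixed at $v$. Then $\cH f$ is the simple module $L=\pi_v^{\Iw}$. Choose a divisor $D$ prime to $v$ such that $f$ is a function on $\Bun(\FF_q)$, where $\Bun$ classifies $G$-bundles with a trivialisation along $D$ and a Borel reduction at $v$. Cusp forms have finite support. After enlarging $D$, we may and do assume that the support of $f$ lies in a quasi-projective open subscheme $B_0\subset\Bun$. Put $Y=X\setminus(D\cup v)$.

For a finite set $I$ and a representation $W$ of $\hG^I$, consider the compactly supported cohomology sheaves, on $Y^I$, of the stack of shtukas with coefficients in the Satake sheaf $\Sat_W$. We need the following results of V.~Lafforgue \cite{VL} and Xue \cite{Xue}.
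\begin{enumerate}
\item[(S1)] These sheaves are ind-lisse. Their fibre $H_{I,W}$, summed over all degrees, carries an action of $\mathrm{Weil}(Y)^I$, defined using the partial Frobenius maps.
\item[(S2)] The spaces $H_{I,W}$ are functorial in $W$ and compatible with fusion of legs. For trivial $W$ they equal $C_c(\Bun(\FF_q))$.
\item[(S3)] The image of a cusp form under a creation map generates a finite-dimensional continuous representation of $\mathrm{Weil}(Y)^I$. The space $\mathfrak H_\sigma$ is the generalised eigenspace of the excursion operators for the character given by $\sigma$.
\end{enumerate}
Put $\mathbf M=H_{\{1\},\cO(\hG)}$. This is a graded $\hG$-module with $H_{I,W}=(\mathbf M\otimes W)^{\hG}$, and $f\in\mathbf M^{\hG}$.

A modification $\mathcal E\dashrightarrow\mathcal E'$ has a determinant line
\[
\det R\Gamma(X,\ad\mathcal E')\otimes\det R\Gamma(X,\ad\mathcal E)^{-1}.
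\]
It depends only on the formal neighbourhood of the leg, and it is multiplicative under composition. On a stack of iterated shtukas, let $\mathcal L_i$ be the determinant line bundle of the $i$-th leg. Cup product with $c_1(\mathcal L_i)$ is an operator of degree $2$ on $H_{I,W}$. It does not depend on the order of the legs: this is clear off the diagonals, and the sheaves are ind-lisse.

\begin{lemma}\label{lem:algebra}
There are a commutative graded $\hG$-algebra $A\subset\End(\mathbf M)$, a homomorphism $\bsigma:\mathrm{Weil}(Y)\to\hG(A^0)$ and an element $\bxi\in\hg\otimes A^2$ with the following properties. The coefficients of $\bsigma$ and $\bxi$ generate $A$. On $H_{I,\boxtimes U_i}$, an element $w$ of the $i$-th Weil group acts by $\bsigma(w)$ on $U_i$, and $c_1(\mathcal L_i)$ acts by $\bxi$ on $U_i$. Moreover
\begin{equation}\label{eq:twist}
\Ad(\bsigma(w))\bxi=|w|^{-1}\bxi .
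\end{equation}
\end{lemma}

\begin{proof}
We argue as in \cite{LZ}. An operator on $H_{\{1,2\},U\boxtimes W}=(\mathbf M\otimes U\otimes W)^{\hG}$ which is natural in $W$ is the same as an equivariant endomorphism of $\mathbf M\otimes U$. It is therefore a matrix with entries in $\End(\mathbf M)$. Apply this to $w$ and to $c_1(\mathcal L_1)$, and let $A$ be generated by all the entries.

The $j$-th partial Frobenius pulls $\mathcal L_i$ back to $\mathcal L_i$ if $j\ne i$, and to $\mathcal L_i^{\otimes q}$ if $j=i$. Hence operators attached to different legs commute. Using three legs, we see that $A$ is commutative. The case $j=i$ gives \eqref{eq:twist}. Finally, under fusion of two legs the matrices of $w$ are multiplicative and those of $c_1$ are additive. By Tannaka duality they come from $\hG(A)$ and from $\hg\otimes A$.
\end{proof}

\subsection{The support of a cusp form}

Put $A_f=A/\mathrm{Ann}(f)$. By (S3), the entries of all the $\bsigma(w)$ in a faithful representation span a finite-dimensional subspace of $A_f\cong Af$. So $A_f$ is a finitely generated algebra. Let $\Supp(f)$ be the set of its $E$-points.

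A point of $\Supp(f)$ is a pair $(\sigma',\xi)$, where $\sigma':\mathrm{Weil}(Y)\to\hG(E)$ is continuous and $\Ad(\sigma'(w))\xi=|w|^{-1}\xi$. In particular $\xi$ is nilpotent. Invariant functions of $\bsigma(w_1),\dots,\bsigma(w_n)$ act on $f$ as excursion operators, so $\sigma'$ has semisimplification $\sigma$. The set $\Supp(f)$ is stable under conjugation, under scaling of $\xi$, and under limits along these actions.

By \cite[Th\'eor\`eme~VII.6]{LL}, each irreducible constituent of $\sigma$ in a representation of $\hG$ is pure of some real weight. The grading by weights respects tensor products. It therefore defines a real semisimple $\nu\in\hg$, commuting with $\sigma$, such that
\[
\sigma_0(w)=\sigma(w)|w|^{-\nu}
\]
is pure of weight $0$.

\begin{lemma}[Normal form]\label{lem:normal}
Let $(\sigma',\xi)\in\Supp(f)$, and complete $\xi$ to a triple $(\xi^+,h,\xi)$. After conjugating $\sigma$, we have $(\sigma,\xi)\in\Supp(f)$ and
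\[
\sigma(w)=\sigma_0(w)\,|w|^{h/2+\nu'},\qquad \|\nu\|^2=\|h/2\|^2+\|\nu'\|^2,
\]
where $\sigma_0$ and $\nu'=\nu-h/2$ commute with each other and with the triple.
\end{lemma}

\begin{proof}
The image of $\sigma'$ lies in the stabiliser of the line $E\xi$. The centraliser $N$ of $h$ in this stabiliser is a Levi factor, and $h$ has negative weights on the unipotent radical. Conjugate by the cocharacter $h$, rescale to keep $\xi$ fixed, and pass to the limit. This moves the image of $\sigma'$ into $N$. A second such limit, along a cocharacter of $N$, makes the Zariski closure of the image reductive. Then $\sigma'$ is conjugate to $\sigma$, and we rename it $\sigma$.

Let $w$ be a Frobenius element at a point of $Y$. The element $|w|^\nu$ is the hyperbolic part of $\sigma(w)$. Like $\sigma(w)$, it fixes $h$ and multiplies $\xi$ by $|w|^{-1}$. Hence $\nu'$ and $\sigma_0$ centralise the triple, and $\nu'$ is orthogonal to $h=[\xi^+,\xi]$.
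\end{proof}

By Theorem~\ref{thm:local}, inertia at $v$ acts in $\sigma$ by $\tau\mapsto\exp(t_\ell(\tau)x)$, where $t_\ell$ is the $\ell$-adic tame character. Thus $\sigma_v=(s,x)$, where $s$ is the semisimple part of $\sigma(\Fr_v)$.

\begin{lemma}\label{lem:localise}
Let $(\sigma,\xi)$ be in normal form. Then $(s,x,\xi)$ has the shape described in Lemma~\ref{lem:generic}, with $h_2=h$ and with $\nu'$ as in Lemma~\ref{lem:normal}. It lies in the closure of the conjugacy class of $(\sigma(\Fr_v),x,\xi)$.
\end{lemma}

\begin{proof}
Let $M$ be the centraliser of $\nu'$ and of $(\xi^+,h,\xi)$. It is reductive and contains the image of $\sigma_0$. Let $\sigma_0(\Fr_v)=s_0u_0$ be the Jordan decomposition. Choose a triple $(x,h_1,x^-)$ in $\Lie M$ with $h_1$ fixed by $s_0$. Then $c=s_0q_v^{-h_1/2}$ centralises this triple. Since $\sigma_0$ is pure of weight $0$, the weight-monodromy theorem \cite[1.8.4]{De} says that $c$ is compact. This is the first claim.

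The element $u_0$ fixes $x$ and commutes with $s_0$, hence with $c$ and $h_1$. So it lies in the reductive group $Z_M(c,x,h_1,x^-)$. A cocharacter of that group contracts $u_0$ to $1$ and fixes $s$, $x$ and $\xi$.
\end{proof}

\subsection{Main result}

\begin{theorem}[See also Theorem~\ref{intro:main}]\label{thm:main}
Let $\pi$ be cuspidal with parameter $\sigma$, and suppose that $\pi_v$ is Iwahori-spherical.
\begin{enumerate}
\item[(a)] For every $q$, the parameter $\sigma_v$ has the same infinitesimal parameter as $\pi_v$, and $C_{\sigma_v}$ lies in the support of $\cP(\pi_v)$.
\item[(b)] If $q\ge q_0$, then $\pi_v\in\Pi^{\ABV}_{\sigma_v}(G(F_v))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\epsilon=\log_qC$. Theorem~\ref{thm:lefschetz} provides a point of $\Supp(f)$ with $\|\nu\|\le\|h/2\|+\epsilon$. Put it in normal form. By Lemma~\ref{lem:localise} and Theorem~\ref{thm:local}, the central character of $L$ is $s$, and
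\[
(x,\xi)\in\SSu\cP(\pi_v).
\]
Projecting to $V_s$ gives (a).

Let $m_0$ be the largest norm of a neutral element in $\hg$. Then
\[
\|\nu'\|^2=\|\nu\|^2-\|h/2\|^2\le\epsilon(m_0+\epsilon).
\]
Choose $q_0$ so that the right side is less than $1$ for $q\ge q_0$. Now (b) follows from Lemma~\ref{lem:generic}.
\end{proof}

The next statement is the only one that uses \cite{OA1}. By Theorem~1.1 there, $2\nu$ is a neutral element of a nilpotent orbit $\cO_\pi$, the Arthur orbit of $\pi$.

\begin{corollary}\label{cor:arthur}
After enlarging $q_0$, for $q\ge q_0$ there is an Arthur parameter $\psi$, with $\SL_2$ of type $\cO_\pi$ and associated Langlands parameter $\sigma$, such that $\pi_v\in\Pi_{\psi_v}(G(F_v))$ at every Iwahori-spherical place $v$.
\end{corollary}

\begin{proof}
Both $\|\nu\|$ and $\|h/2\|$ belong to the finite set of half-norms of neutral elements, and they differ by at most $\epsilon$. For small $\epsilon$ they are equal, so $\nu'=0$. Take $\psi$ to be the product of $\sigma_0$ with the $\SL_2$ attached to $\xi$, and apply Theorem~\ref{thm:main} at each place.
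\end{proof}

\subsection{The case of $G_2$}

Let $G=G_2$ and suppose that $\pi_v$ has the subregular infinitesimal parameter. There are five Iwahori-spherical candidates, denoted $\pi_0,\pi_1,\pi_2,\pi_3,\pi_3^\varrho$ in \cite{CFZ}. All five are unitary, so unitarity cannot choose among them. The packets computed in \cite{CFZ} depend only on $\cH$ and $\hG$, and Corollary~\ref{cor:arthur} gives Table~\ref{table:G2}. For example, $\pi_2$ can occur only when the Arthur $\SL_2$ is a root subgroup.

\begin{table}[ht]
\caption{Possible Iwahori-spherical components with subregular infinitesimal parameter, for $q\ge q_0$}\label{table:G2}
\[
\begin{array}{|l|c|l|}
\hline
\text{Arthur orbit }\cO_\pi&\psi_v&\text{possible }\pi_v\\
\hline
\text{subregular}&\psi_0&\pi_0,\ \pi_1\\
\text{short root}&\psi_1&\pi_1,\ \pi_2\\
\text{long root}&\psi_2&\pi_2,\ \pi_3^\varrho\\
\text{zero}&\psi_3&\pi_3,\ \pi_3^\varrho\\
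\hline
\end{array}
\]
\end{table}

\section{Singular support of the coherent Springer sheaf}\label{sec:local}

In this section $q$ is arbitrary, and we prove the following.

\begin{theorem}[See also Theorem~\ref{intro:local}]\label{thm:local}
Let $(\sigma',\xi)\in\Supp(f)$. Then inertia at $v$ acts in $\sigma'$ by $\exp(t_\ell(\tau)x)$, for a nilpotent $x$. Suppose that $s$ is semisimple and that $(s,x,\xi)$ lies in the closure of the conjugacy class of $(\sigma'(\Fr_v),x,\xi)$. Then $L$ has central character $s$, and $(x,\xi)\in\SSu\cP(L)$.
\end{theorem}

Categories are dg categories, fibres are derived, and $\Coh$ denotes bounded complexes with coherent cohomology.

\subsection{Coherent singular support}\label{ssec:ss}

Let $Q$ be the zero fibre of a map from a smooth affine variety $P$ to a vector space $U$. For $\cK\in\Coh(Q)$, the cohomology operators make $\Ext^*(\cK,\cK)$ a finite algebra over
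\[
\cO(P)\otimes\Sym(U[-2])=\cO(P\times U^*).
\]
Its support is the singular support $\SSu\cK$. It lies in the set of $(y,\xi)$ such that $y\in Q$ and $\xi$ kills the image of $T_yP$. It is independent of the presentation of $Q$ and local in the smooth topology \cite{AG}.

Represent $\cK$ by a bounded dg module over the Koszul algebra $\cO(P)\otimes\bigwedge U^*$. Using a finite resolution of the residue field $E_y$, put
\[
\Ev_{y,\xi}\cK=H\bigl(\cK\otimes^{L}_{\cO(P)}E_y,\ d+\xi\bigr).
\]
This is a homological functor to finite-dimensional $\mathbb Z/2$-graded spaces. By the pointwise description of singular support (\cite{AvB}, \cite[Appendix~D]{AG}) and Koszul duality,
\begin{equation}\label{eq:pointwise}
(y,\xi)\in\SSu\cK\iff\Ev_{y,\xi}\cK\ne0 .
\end{equation}

\subsection{The coherent Springer sheaf}

Let $\Loc$ be the zero fibre of
\[
\hG\times\hg\to\hg,\qquad(g,x)\mapsto\Ad(g)x-q_vx .
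\]
Singular supports on $\Loc$ consist of triples $(g,x,\xi)$. When $g=s$ is semisimple, $(x,\xi)\in\Lambda_s$.

Let $\tN$ be the Springer resolution. Let $\widetilde\Loc\subset\hG\times\tN$ be the derived locus of pairs $(g,y)$ such that $y$ is fixed by $g$ composed with dilation by $q_v^{-1}$. The coherent Springer sheaf $\cS$ is the direct image of $\cO_{\widetilde\Loc}$ on $\Loc$. By \cite{BCHN1}, its equivariant endomorphism algebra is $\cH$, with $E[\hT]$ acting through the natural map $\widetilde\Loc\to\hT$.

\begin{proposition}\label{prop:springer}
Let $L$ be a simple $\cH$-module and let $s$ be semisimple. Suppose that $(s,x,\xi)$ lies in the singular support of the cone of $a:\cS\to\cS$ for every $a\in\cH$ with $aL=0$. Then $L$ has central character $s$, and $(x,\xi)\in\SSu\cP(L)$.
\end{proposition}

\begin{proof}
Taking $a=0$ shows that $(x,\xi)\in\Lambda_s$.

We first pass to a slice. Let $\Loc'$ be the zero fibre of the restricted map $H_s\times V_s\to V_s$. For $g\in H_s$ near $s$, the operator $\Ad(g)-1$ is invertible on $\hg/\Lie H_s$, and $\Ad(g)-q_v$ is invertible on $\hg/V_s$. So $\Loc'/H_s\to\Loc/\hG$ is \'etale near $g=s$. For the same reason, applied to normal bundles, the derived fixed locus of such a $g$ on $\tN$ equals its derived fixed locus on $\bigsqcup_t\widetilde V_t$. Hence $\cS$ pulls back to $\cS'=\bigoplus_t\cS_t$, where $\cS_t$ comes from $\widetilde V_t$.

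Put $\mathbf N=\Ev_{(s,x),\xi}\cS'$, computed on the slice. It is a finite-dimensional $\cH$-module, and its generalised $t$-weight space is $\Ev_{(s,x),\xi}\cS_t$.

To compute this space, write $g=s\exp(b)$ on the formal neighbourhood of $s$ in $H_s$. The fixed loci become the derived zero loci of the vector field defined by $b$, on $\widetilde V_t$ and on $V_s$. Their structure sheaves are the complexes of differential forms with contraction by $b$. Along $b=0$ the differentials vanish, and $\xi\in V_s^*$ acts by exterior product with $d(\xi\circ\rho_t)$, up to a nonzero scalar. Thus $\Ev_{(s,x),\xi}\cS_t$ is the cohomology of the derived fibre at $(x,\xi)$ of the complex
\[
\mathcal R_t=R(\rho_t\times1)_*\Bigl(\Omega^\bullet_{\widetilde V_t}\boxtimes\cO_{V_s^*},\ d(\xi\circ\rho_t)\wedge\Bigr)
\qquad\text{on }T^*V_s=V_s\times V_s^* .
\]

By Laumon's formula \cite{Lau}, $\mathcal R_t$ is, up to shift, the associated graded of the filtered $\mathcal D$-module direct image of $\cO_{\widetilde V_t}$. By Saito's decomposition theorem \cite{Sai}, that direct image is a sum of shifts of Hodge modules, compatibly with the filtrations. The local systems involved have finite monodromy, so the Hodge filtration on each simple summand is unique up to shift. Let $\cG(L')$ be the associated graded of the Hodge module attached to $\cP(L')$. Its support is $\SSu\cP(L')$. By (L1), $\mathcal R_t$ is a sum of shifts of the $\cG(L')$, where $L'$ has central character $s$ and occurs $\dim L'_t$ times.

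Let $n(L')$ be the total dimension of the derived fibre of $\cG(L')$ at $(x,\xi)$. We have shown that $\dim\mathbf N_t=\sum_{L'}n(L')\dim L'_t$ for all $t$. By (L2), $L'$ occurs $n(L')$ times in $\mathbf N$. So the constituents of $\mathbf N$ are exactly the modules $L'$ with central character $s$ and $(x,\xi)\in\SSu\cP(L')$.

Suppose $L$ is not among them. By the Chinese remainder theorem, some $a\in\cH$ kills $L$ and is invertible on $\mathbf N$. By \eqref{eq:pointwise}, $(s,x,\xi)$ is then not in the singular support of the cone of $a$. This contradicts the hypothesis.
\end{proof}

\subsection{The affine Hecke category}

Fix a geometric point $\bar v$ over $v$. Let $\mathscr C=D^b_c(\Iw\backslash LG/\Iw)$ be the affine Hecke category at $\bar v$. Let $Z_U\in\mathscr C$ be the nearby cycles of $\Sat_U$. By \cite{Ga}, $U\mapsto Z_U$ is monoidal, and inertia acts on $Z_U$ by $\exp(t_\ell(\tau)x_U)$ with $x_U$ nilpotent. The choice of $\Fr_v$ gives $Z_U$ a Weil structure. We use the following two theorems, in the dg form given in \cite{Zhu}.
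\begin{enumerate}
\item[(B1)] (\cite{AB,Bez}) There is a monoidal equivalence
\[
\mathscr C\simeq\Coh\bigl((\tN\times_{\hg}\tN)/\hG\bigr)
\]
which takes Frobenius to dilation by $q_v$. It takes $U\mapsto Z_U$, with its monoidal and Weil structures, to $U\mapsto\cO_\Delta\otimes U$, and it takes $x_U$ to the tautological endomorphism.
\item[(B2)] (\cite{BCHN1,Zhu}) The Frobenius-twisted categorical trace of $\mathscr C$ embeds fully faithfully in $\Coh(\Loc/\hG)$. The universal trace functor $\Tr$ is pull-push along the zero fibres of
\begin{equation}\label{eq:corr}
\tN\times\tN\longleftarrow\hG\times\tN\longrightarrow\hG\times\hg ,
\end{equation}
a diagram of smooth varieties over $\hg$. Thus $\Tr(Z_U)=\cS\otimes U$. The trace isomorphism $\Tr(Z_U*Z_W)\cong\Tr(Z_W*Z_U)$ is the tautological automorphism of the factor $U$. The class of a Weil object of $\mathscr C$ in $\End(\cS)=\cH$ is its trace function.
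\end{enumerate}

Let $\xi_U:Z_U\to Z_U[2]$ be obtained by applying nearby cycles to the Chern class of the determinant line bundle.

\begin{lemma}\label{lem:xi}
Up to a nonzero scalar independent of $U$ and $W$, the morphism $\Tr(\xi_U*1_{Z_W})$ is the cohomology operator $\cS\to\cS\otimes\hg[2]$, acting on the factor $U$ of $\cS\otimes U\otimes W$.
\end{lemma}

\begin{proof}
On $\Sat_U$, the Chern class is obtained from one class in $\Ext^2(\Sat_1,\Sat_{\hg})$ by convolving with $\Sat_U$ and applying the action $\hg\otimes U\to U$; see \cite{BF}. So $\xi_U$ is obtained in the same way from a class $\Xi\in\Ext^2(Z_1,Z_{\hg})$. This class is nonzero, since it induces the Lefschetz operator on the cohomology of $\Sat_U$. Its Frobenius eigenvalue is inverse to that of monodromy. Under (B1) it therefore has weight $-1$ for dilation, where linear functions on $\hg$ have weight $1$.

The relative tangent complex of $\tN\to\hg$ is $\hg/\hb\to\hg/\hn$, in degrees $0$ and $1$. Hence $R\mathcal Hom(\cO_\Delta,\cO_\Delta)$ has a filtration with associated graded
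\[
\Sym\bigl((\hg/\hb)[-1]\oplus(\hg/\hn)[-2]\bigr)\quad\text{on }\tN,
\]
where the two bundles have weights $0$ and $-1$. In degree $2$ and weight $-1$, only the sections of $\hg/\hn$ over the flag variety contribute. Now $\Hom_{\hB}(\hg,\hg/\hn)$ is one-dimensional, because $\hg$ is generated by its lowest weight vector. So the weight $-1$ part of $\Ext^2(\cO_\Delta,\cO_\Delta\otimes\hg)$ has dimension at most one. It contains the cohomology operator of the zero fibre of $\tN\times\tN\to\hg$, whose symbol is the projection $\hg\to\hg/\hn$. Thus $\Xi$ is a nonzero multiple of that operator.

Cohomology operators come from the action of the group $0\times_{\hg}0$ on zero fibres. They therefore commute with pull-push along the zero fibres of \eqref{eq:corr}.
\end{proof}

\subsection{Shtukas with a leg at $v$}

Let $\Sht_{\bar v}$ be the ind-stack of shtukas on $\Bun$ with one leg, placed at $\bar v$. It maps to $\Iw\backslash LG/\Iw$. For $\cF\in\mathscr C$ put
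\[
\cI(\cF)=R\Gamma_c(\Sht_{\bar v},\cF).
\]

\begin{lemma}\label{lem:trace}
The functor $\cI$ factors through $\Tr$. The resulting action of $\cH=\End(\cS)$ on $\cI(Z_1)=C_c(\Bun(\FF_q))$ is the usual one.
\end{lemma}

\begin{proof}
Let $\Sht^{(n)}$ be the perfection of the stack of iterated shtukas with $n+1$ legs, all at $\bar v$. The $(\deg v)$-th power of the first partial Frobenius is an automorphism of $\Sht^{(n)}$ which moves the first modification to the end. Call it rotation. Composing adjacent modifications, and composing after one rotation, makes $\Sht^{(\bullet)}$ a simplicial ind-stack. Equivalently, $\Sht^{(n)}$ classifies $n+1$ points of $\Sht_{\bar v}$ which are identified away from $v$.

The face maps are ind-proper. By Beauville--Laszlo gluing, they are base changes of the face maps for local shtukas. Proper base change then shows that the functors
\[
(\cF_0,\dots,\cF_n)\longmapsto R\Gamma_c(\Sht^{(n)},\cF_0\,\widetilde\boxtimes\cdots\widetilde\boxtimes\,\cF_n)
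\]
form an augmentation of the twisted cyclic bar construction of $\mathscr C$. The categorical trace is the colimit of that construction.

The class of a Weil object acts by coevaluation, rotation and evaluation. The algebra $\cH$ is generated by the classes of constant sheaves on Schubert varieties of dimension at most $1$. These varieties are smooth, so the creation and annihilation correspondences meet transversally after rotation. Their intersection is the usual Hecke correspondence, exactly as for minuscule coweights in \cite[Section~6]{VL}.
\end{proof}

We also write $\cI$ for the induced functor on the trace category. Put $R=\cO(\hG\times\hg\times\hg)$, with coordinates $(g,x,\xi)$. Let $\cK$ be $\cS$, or the cone of an element of $\cH$. By full faithfulness in (B2), every $\cK\otimes U$ lies in the trace category, and
\[
\mathbf M(\cK)=H^*\cI\bigl(\cK\otimes\cO(\hG)\bigr)
\]
is a module over the non-equivariant algebra $\Ext^*_{\Loc}(\cK,\cK)$. In particular,
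\begin{equation}\label{eq:torsion}
\mathbf M(\cK)\ \text{is an $R$-module killed by a power of the ideal of }\SSu\cK .
\end{equation}

The Iwahori group scheme extends the stack of shtukas across $v$. The canonical map from the compactly supported cohomology of nearby cycles to that of the generic fibre gives $H^*\cI(Z_U)\to H_{\{1\},U}$. We obtain
\[
\mathrm{sp}:\mathbf M(\cS)\to\mathbf M ,
\]
which is the identity on $\hG$-invariants. We do not need to know that it is bijective.

\begin{lemma}\label{lem:sp}
After rescaling $\xi$, the map $\mathrm{sp}$ intertwines the matrix coefficients of $g$, $\exp(t_\ell(\tau)x)$ and $\xi$ with those of $\bsigma(\Fr_v)$, $\bsigma(\tau)$ and $\bxi$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:algebra}, it is enough to compare operators on the first leg of the map $H^*\cI(Z_U*Z_W)\to H_{\{1,2\},U\boxtimes W}$.

Let $\bar\eta$ be a geometric generic point of the strictly henselian disc at $\bar v$. On the stack of two-step shtukas, restrict $\Sat_U\widetilde\boxtimes\Sat_W$ to $\bar\eta\times\bar\eta$, push forward, and restrict to $(\bar v,\bar v)$. On local models the sheaf is an external product, so the K\"unneth formula identifies the result with $Z_U\widetilde\boxtimes Z_W$. The cohomology sheaves are constant on $\bar\eta\times\bar\eta$ by \cite{Xue}. Base change thus gives a map $H^*\cI(Z_U*Z_W)\to H_{\{1,2\},U\boxtimes W}$. Restricting to the diagonal shows that this map is $\mathrm{sp}$, since that restriction defines both fusion and the monoidal structure of $Z$.

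The construction is natural for morphisms of $\Sat_U$ and for automorphisms of the first factor $\bar\eta$. So it matches $\xi_U*1$ with $c_1(\mathcal L_1)$, and $\exp(t_\ell(\tau)x_U)*1$ with $\tau$. By (B1) and Lemma~\ref{lem:xi}, this treats $x$ and $\xi$.

It is also natural for the $(\deg v)$-th power of the first partial Frobenius, lifted to $\bar\eta$ by means of $\Fr_v$. On the generic side this is, by definition, the action of $(\Fr_v^{-1},1)$. On the special side it is rotation, combined with the Weil structure of $Z_U$. By (B2) this is $g^{-1}$; the sign of the exponent is forced by the commutation relation with $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
By Lemma~\ref{lem:sp}, a polynomial in the coefficients of $g$, $\exp(t_\ell(\tau)x)$ and $\xi$ which kills $f\in\mathbf M(\cS)$ also vanishes at every point of $\Supp(f)$. In particular, inertia acts as stated.

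Let $a\in\cH$ kill $L$, and let $\cK$ be the cone of $a$ on $\cS$. Then $af=0$ by Lemma~\ref{lem:trace}. So $f$ lies in the image of the $R$-linear boundary map $\mathbf M(\cK)\to\mathbf M(\cS)$. By \eqref{eq:torsion}, a power of the ideal of $\SSu\cK$ kills $f$. Hence $(\sigma'(\Fr_v),x,\xi)\in\SSu\cK$; the rescaling of $\xi$ is harmless because $\SSu\cK$ is conic.

The set $\SSu\cK$ is closed and stable under conjugation, so it contains $(s,x,\xi)$. This holds for every such $a$, and Proposition~\ref{prop:springer} applies.
\end{proof}

\section{Hard Lefschetz and the size of Hecke eigenvalues}\label{sec:lefschetz}

Again $q$ is arbitrary. Let $m$ be the largest value of $\|h_\xi\|$ for $(\sigma',\xi)\in\Supp(f)$.

\begin{theorem}[See also Theorem~\ref{intro:lefschetz}]\label{thm:lefschetz}
There is a constant $C>1$, depending only on the root system, such that $\|\nu\|\le m/2+\log_qC$.
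\end{theorem}

Below, constants implied by $O(\cdot)$ may depend on everything except the highest weight $\mu$.

\subsection{Powers of the Lefschetz operator}

\begin{lemma}\label{lem:nilpotent}
There is a constant $b_0$ such that $\bxi^b=0$ on $U_\mu\otimes A_f$ whenever $b\ge m\|\mu\|+b_0$.
\end{lemma}

\begin{proof}
By primary decomposition, $A_f$ embeds in a finite product of Artinian local algebras, each a quotient of a localisation of $A_f$. Consider one of them. Choose a coefficient field and extend it to an algebraically closed field. Write $\bxi=\xi_0+\eta$, where $\xi_0$ is defined over that field and $\eta$ has entries in the maximal ideal $\mathfrak m$. Say $\mathfrak m^N=0$.

The orbit of $\xi_0$ occurs in $\Supp(f)$, so $\xi_0$ has a neutral element $h$ with $\|h\|\le m$. The weights of $h$ on $U_\mu$ lie between $-m\|\mu\|$ and $m\|\mu\|$. The operator $\xi_0$ lowers weights by $2$, and $\eta$ raises them by at most $m$. A nonzero word of length $b$ in $\xi_0$ and $\eta$ contains fewer than $N$ letters $\eta$. Hence $2(b-N)-Nm\le2m\|\mu\|$.
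\end{proof}

Fix a closed point $u\in Y$, of degree $d$. Let $T=T_\mu$ be the composite of the Hecke functors attached to $U_\mu$ at the $d$ geometric points above $u$. It is defined over $\FF_q$. On trace functions it induces the spherical Hecke operator at $u$ attached to $U_\mu$, up to sign.

The functor $T$ is a direct image along a projective morphism, and the determinant line bundle, or its inverse, is relatively ample. Let $\mathsf c:T\to T[2]$ be its Chern class. The functor $T^\vee$ attached to $U_\mu^*$ is left adjoint to $T$, with unit given by coevaluation. Define
\[
\theta_j:\ \mathrm{id}\longrightarrow TT^\vee\xrightarrow{\ \mathsf c^j\ }TT^\vee[2j].
\]

These functors and maps are given by kernels on $\Bun\times\Bun$. For a kernel $\cK$, let $\Sh(\cK)$ be the compactly supported cohomology of its restriction to the graph of Frobenius. By base change, $\Sh(\mathrm{id})=C_c(\Bun(\FF_q))$, and $\Sh(TT^\vee)$ is the cohomology of shtukas with $2d$ legs above $u$.

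By (S1), (S2) and Lemma~\ref{lem:algebra}, $\Sh(\theta_j)f$ is obtained by applying to $f$ the entries of the matrix $\bxi^j$ on $U_\mu^{\otimes d}$. Lemma~\ref{lem:nilpotent} therefore gives
\begin{equation}\label{eq:kills}
\Sh(\theta_j)f=0\qquad\text{for }j\ge j_\mu:=d\,\lceil m\|\mu\|+b_0\rceil .
\end{equation}

\subsection{Constituents of high weight}

Choose $y_0\in B_0(\FF_q)$ with $f(y_0)\ne0$, and let $\delta=y_{0!}E$ on $\Bun$. For a complex $\cG$ on $B_0$, defined over $\FF_q$, put
\[
\langle\cG,f\rangle=\sum_{y\in B_0(\FF_q)}f(y)\trace(\mathrm{Frob}_y,\cG_y).
\]
By a \emph{constituent} of a complex we mean a Jordan--H\"older factor, over $\FF_q$, of one of its perverse cohomology sheaves.

\begin{proposition}\label{prop:orthogonal}
If $\cG$ is a constituent of $(T\delta)|_{B_0}$ of weight at least $j_\mu$, then $\langle\cG,f\rangle=0$.
\end{proposition}

\begin{proof}
The complex $(T\delta)|_{B_0}$ depends only on the restriction of $\delta$ to a quasi-compact open substack. There $\delta$ has weights $\le0$ and perverse degrees $\le0$, so its constituents have weights $\le0$. We extend simple perverse sheaves to all of $\Bun$ by intermediate extension.

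Then $\cG$ is a constituent of $\pH^j(T\cF)$, for some $j$ and some pure perverse sheaf $\cF$ of weight $\le0$. The sheaf $\pH^j(T\cF)$ is pure of weight at most $j$. Hence $j\ge j_\mu$.

We now work over $\overline\FF_q$. By the decomposition theorem and relative hard Lefschetz \cite{BBD}, $\cG$ is a summand of $\pH^{-j}(T\cF)$, and there is a map
\[
a:\cG\to T\cF[-j]\qquad\text{such that}\qquad\mathsf c^j\circ a:\cG\to T\cF[j]
\]
has a left inverse. Let $a':T^\vee\cG\to\cF[-j]$ be adjoint to $a$. By naturality of $\mathsf c$,
\[
\mathsf c^j\circ a=T(a')\circ\theta_j(\cG).
\]
So $\theta_j(\cG)$ has a left inverse $r:TT^\vee\cG[2j]\to\cG$.

For any kernel $\cK$, a map $r':\cK(\cG)\to\cG$ is the same as a map $\cK\to\cG\boxtimes\mathbb D\cG$. Restrict it to the graph of Frobenius, use the Weil structure of $\cG$ and the pairing $\cG\otimes\mathbb D\cG\to\omega_{\Bun}$, and integrate. This gives a linear form $\tau(r')$ on $\Sh(\cK)$, natural in $\cK$. Consequently
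\[
\tau(\mathrm{id}_\cG)(f)=\tau(r)\bigl(\Sh(\theta_j)f\bigr)=0
\]
by \eqref{eq:kills}.

The value of $\tau(\mathrm{id}_\cG)$ on the characteristic function of $y\in B_0(\FF_q)$ is the Lefschetz--Verdier local term of Frobenius at $y$. As $B_0$ is a scheme, this local term is $\trace(\mathrm{Frob}_y,\cG_y)$ by \cite[Theorem~2.1.3]{Var}. Thus $\langle\cG,f\rangle=\tau(\mathrm{id}_\cG)(f)=0$.
\end{proof}

\subsection{Betti numbers}

It is essential that the constant $C$ in the next lemma is independent of the curve and of the level.

\begin{lemma}\label{lem:betti}
There is a constant $C>1$, depending only on the root system, such that for every variety $S$ over an algebraically closed field $k\supset\FF_q$ and every map $S\to\Bun$,
\[
\dim H^*_c(S,T_\mu\delta)=O\bigl(C^{d\|\mu\|}\bigr).
\]
\end{lemma}

\begin{proof}
The letters $c_i$ denote constants that depend only on the root system. Modifying $y_0$ at the points $u_1,\dots,u_d$ above $u$ gives a map $\Gr^d\to\Bun$. The complex $T_\mu\delta$ is the direct image with compact supports of a product of intersection complexes. The intersection complex of $U_\mu$ has constant cohomology sheaves on the strata $\Gr_\lambda$, and their ranks add up to at most $\dim U_\mu$. This is polynomial in $\|\mu\|$. It therefore suffices to bound the Betti numbers of
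\[
S_{\underline\lambda}=S\times_{\Bun}\textstyle\prod_i\Gr_{\lambda_i},\qquad\|\lambda_i\|\le\|\mu\| .
\]

Choose representations $W_1,\dots,W_e$ of $G$ over $\mathbb Z$, consisting of a faithful one and of Weyl modules whose highest weights span the rational weight space. The orders of pole of an element of $G(k((t)))$ in the $W_j$ determine its stratum. For $\underline n=(n_{ij})$, let $S(\underline n)\subset S\times_{\Bun}\Gr^d$ be the closed locus where the order of pole at $u_i$ in $W_j$ is at most $n_{ij}$.

Then $S_{\underline\lambda}$ is the complement, in some $S(\underline n)$, of $de$ closed subsets. All their intersections are of the same form, with $n_{ij}\le c_1\|\mu\|$. By Mayer--Vietoris it suffices to treat $S(\underline n)$.

Choose $\infty\in X(k)$ outside $u\cup D\cup v$. Over an algebraically closed field, every $G$-bundle is trivial on $X\setminus\infty$ \cite{DS}. We may stratify $S$ and pass to finite flat covers of the strata, since cohomology injects into that of such a cover. So we may assume that $S$ is affine, and that both $y_0$ and the family over $S$ are trivialised on $X\setminus\infty$.

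A point of $S(\underline n)$ is now a pair $(z,\gamma)$, where $z\in S$ and $\gamma$ is a function on $X\setminus(u\cup\infty)$ with values in $\prod_j\End W_j$, subject to three conditions.
\begin{enumerate}
\item The poles of $\gamma$ have order at most $n_{ij}$ at $u_i$, and order $O(1)$ at $\infty$. So $\gamma$ ranges over a vector space of dimension at most $c_2d\|\mu\|+O(1)$.
\item The function $\gamma$ takes values in $G$. As $G$ is semisimple, it is closed in $\prod_j\End W_j$. Its equations, applied to $\gamma$, give at most $c_3d\|\mu\|+O(1)$ equations of degree at most $c_4$. We take $c_4\ge2$.
\item The map $\gamma$ extends to an isomorphism of bundles at $\infty$ and respects the level structures. This is a closed condition, independent of $\mu$, on $z$ and a jet of $\gamma$ of fixed order along $D\cup v\cup\infty$.
\end{enumerate}
Add $O(1)$ coordinates, for $z$, for the jet, and for the monomials that occur in (3) and in the equations of $S$. Those conditions then become $O(1)$ equations of degree at most $2$.

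By Katz \cite[Theorem~12]{Ka}, a subvariety of $\mathbb A^n$ defined by $r$ equations of degree at most $c_4$ has total compactly supported Betti number at most $3(c_4+2)^{n+r}$. The bound is stated over finite fields, and it extends to $k$ by spreading out. Here $n+r\le(c_2+c_3)d\|\mu\|+O(1)$, which proves the lemma.
\end{proof}

\begin{corollary}\label{cor:stalks}
For $y\in B_0(\FF_q)$ we have $\sum_{\cG}\dim H^*(\cG_y)=O(C^{d\|\mu\|})$, where $\cG$ runs over the constituents of $(T_\mu\delta)|_{B_0}$, with multiplicity.
\end{corollary}

\begin{proof}
Embed $B_0$ in a projective space. The complexity of a complex, in the sense of \cite{SFFK}, is the largest total Betti number of its restriction to a geometric generic linear section. Applying Lemma~\ref{lem:betti} to these finitely many sections shows that $(T_\mu\delta)|_{B_0}$ has complexity $O(C^{d\|\mu\|})$. By \cite[Theorem~6.15]{SFFK}, the same bound holds for the sum of the complexities of its geometric constituents. By \cite[Theorem~6.8]{SFFK}, the dimension of a stalk is at most a fixed multiple of the complexity.
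\end{proof}

\subsection{Hecke eigenvalues}

\begin{proof}[Proof of Theorem~\ref{thm:lefschetz}]
Since $f$ is a Hecke eigenform at $u$,
\[
\langle T_\mu\delta,f\rangle=\pm\trace(t,U_\mu)\,f(y_0).
\]
Here $t$ is $\sigma(\Fr_u)$ or its inverse, so its hyperbolic part is $q^{\pm d\nu}$.

Expand the left side over constituents. By Proposition~\ref{prop:orthogonal}, only those of weight less than $j_\mu$ contribute. Their stalks lie in degrees $\le0$, so the Frobenius eigenvalues on them have absolute value at most $q^{j_\mu/2}$. Corollary~\ref{cor:stalks} gives
\begin{equation}\label{eq:bound}
\trace(t,U_\mu)=O\bigl((Cq^{m/2})^{d\|\mu\|}\bigr).
\end{equation}

Fix a dominant weight $\lambda$. By Weyl's character formula, $g\mapsto\trace(g^n,U_\lambda)$ is a signed sum of at most $\dim U_\lambda$ irreducible characters. Their highest weights have norm at most $n\|\lambda\|+2\|\rho\|$, where $\rho$ is half the sum of the positive roots. The spectral radius of $t$ on $U_\lambda$ is $\limsup_n|\trace(t^n,U_\lambda)|^{1/n}$. By \eqref{eq:bound}, it is at most $(Cq^{m/2})^{d\|\lambda\|}$.

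Let $\nu^+$ be the dominant conjugate of $\pm\nu$. We have shown that
\[
\langle\lambda,\nu^+\rangle\le(m/2+\log_qC)\,\|\lambda\|
\]
for every dominant weight $\lambda$. Letting the direction of $\lambda$ approach that of $\nu^+$ completes the proof.
\end{proof}

\end{document}
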